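# Finite Time Blow-Up for Defocusing Wave Equations with Hölder Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that global well-posedness in the energy space can fail for $\rho(x)\partial_t^2u-\Delta u+|u|^{p-1}u=0$ on $\mathbb R^3$, for every $3<p\le 5$. Given $\alpha<(p-3)/(p+1)$, we construct a time independent density, smooth outside one point and arbitrarily close to $1$ in $C^\alpha$, for which arbitrarily small data concentrate a positive amount of energy at a point in finite time. The threshold $p=3$ is optimal. As an application, weak solutions satisfying the energy inequality are not unique.

## Introduction

This article is about real solutions of
$$
\rho(x)\partial_t^2u-\Delta u+|u|^{p-1}u=0,\qquad (u,\partial_tu)|_{t=0}\in H^1(\mathbb R^3)\times L^2(\mathbb R^3), \tag{1}
$$
where the density $\rho$ lies between two positive constants. The equation is defocusing, and it formally conserves the energy
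$$
E(t)=\int e(t,x)\,dx,\qquad e=\tfrac12\rho|\partial_tu|^2+\tfrac12|\nabla u|^2+\tfrac1{p+1}|u|^{p+1}.
$$
For $1\le p\le3$ the nonlinearity is locally Lipschitz from $H^1$ to $L^2$, so (1) is globally well posed for every measurable $\rho$. For larger $p$, compactness provides global weak solutions, but neither uniqueness nor conservation of energy (Lions [15]).

When $\rho=1$, global well-posedness extends to $p<5$ by the work of Jörgens [12] and Ginibre–Velo [9]. It extends to the critical power $p=5$ by the work of Struwe [22], Grillakis [10], Kapitanski [13] and Shatah–Struwe [18]. The critical theory has been carried over to regular variable coefficients [11] and to smooth domains [2]; see [16, 6, 14] for scattering. For coefficients below $C^2$, Strichartz estimates lose derivatives in general [20, 21, 25], though not under certain structural assumptions [8, 7]. Below Lipschitz regularity there are quasimodes localized near a point [4, 3].

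These negative results concern the linear flow, which never concentrates energy. They leave open whether the global theory for $3<p\le5$ needs any smoothness of the medium. For continuous $\rho$ one might think not, since the medium becomes homogeneous under rescaling at any point. To our knowledge, blow-up for defocusing wave equations was previously known only for energy supercritical powers (Tao [24], Shao–Wei–Zhang [17]).

We prove that the global theory fails in the whole range $3<p\le5$. For each $\alpha<(p-3)/(p+1)$ there is a $C^\alpha$ density, as close to $1$ as we wish, for which some arbitrarily small data focus a positive amount of energy into a point in finite time (Theorem 2). For the quintic equation every $\alpha<1/3$ is allowed. Thus $p=3$ is exactly the largest power in $[1,5]$ for which (1) is globally well posed in all Hölder continuous media.

The mechanism is as follows. A shell of radius $R=\lambda^{\beta-1}$, in which $\rho$ oscillates at wave number $2\lambda$ with amplitude about $\lambda^{-\beta}$, is a mirror for waves of frequency $\lambda$. A trapped wave of unit energy has size $R^{-1/2}$ on $|x|\lesssim\lambda^{-1}$, and the nonlinearity acts on it in time $\lambda^2R^{(p+1)/2}$. These times are summable over $\lambda=2^j$ exactly when $\beta<(p-3)/(p+1)$. We use the nonlinearity to double the frequency again and again, which hands the wave to smaller and smaller mirrors.

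There are two obstacles. First, the nonlinear frequency shift destroys the resonance. We restore it with a weak auxiliary wave of lower frequency. Second, errors may grow at each of infinitely many steps. We avoid any stability analysis by solving for the correction with $|x|$ as the evolution variable, starting from the origin. The errors are then carried outwards, and the solution determines the small incoming wave which keeps the cascade on course.

Several ingredients have a history. Quasimodes produced by the instability of Hill's equation appear in Castro–Zuazua [4] and Burq–Planchon [3], and the tuning of one oscillation to each frequency is familiar from embedded eigenvalues [19]. From [3] we also take the method of obtaining $L^1_xL^2_t\to L^\infty_xL^2_t$ bounds by a Gronwall argument in $x$ at fixed time frequency. Exchanging space and time is classical in control theory [26]. Frequency conversion by resonant mixing is standard in optics [1], and step by step transfers of energy are constructed for other equations in [5, 23].

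The article is arranged as follows.

- Section 1 constructs the medium and proves the linear estimates.
- Section 2 builds the cascade, corrects it to an exact solution, and proves blow-up.
- Section 3 deduces the non-uniqueness of weak solutions.
- Appendix A selects non-resonant frequencies.
- Appendix B shows that the coefficient which couples consecutive frequencies is positive.

We close the introduction with the notions of solution and some notation.

**Definition 1.** A *strong solution* on an interval $I$ is a distributional solution with $(u,\partial_tu)\in C(I;H^1\times L^2)$ and $u\in L^{p-1}_{\rm loc}(I;L^{3(p-1)})$. A *weak solution* on $[0,T]$ is a distributional solution such that $(u,\partial_tu)$ is weakly continuous in $H^1\times L^2$ and $E(t)\le E(0)$.

Write $F(u)=|u|^{p-1}u$, which is of class $C^3$ for $p>3$. Strong solutions are unique by the energy estimate, since $\|F(u)-F(v)\|_2\lesssim(\|u\|_{3(p-1)}+\|v\|_{3(p-1)})^{p-1}\|u-v\|_6$. They have $F(u)\in L^1_{\rm loc}L^2$, so they satisfy the local and global energy identities.

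Radial functions are viewed as functions of $r=|x|$, and
$$
(f,g)=\int_0^\infty fg\,r^2dr,\qquad |f|_1=\int_0^\infty|f|\,r\,dr,\qquad \langle s\rangle=1+|s|.
$$
A hat denotes the Fourier transform in $t$. When an index $j$ is present, $X\lessapprox Y$ means $X\le Cj^CY$ with $C$ independent of $j$. We fix a smooth nondecreasing function $\Theta$, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$.

## 1. Sideways estimates

Fix $3<p\le5$ and $0<\alpha<(p-3)/(p+1)$. Choose $0<\sigma\le1/10$ so small that
$$
b=\frac{2+\sigma}{p+1},\qquad \beta=1-2b,\qquad \gamma=b-\frac\sigma2
$$
satisfy $\beta>\alpha$. Then
$$
\tfrac13<b<\tfrac12,\qquad \gamma>\tfrac14,\qquad b(p-1)=2+\sigma-2b<\tfrac32 .
$$
The amplitudes, radii and durations of the cascade will be
$$
A_j=2^{bj},\qquad R_j=A_j^{-2},\qquad \tau_j=j^{200}2^{-\sigma j}.
$$
We also put $P_j=A_j\tau_j^{1/2}=j^{100}2^{\gamma j}$ and $N_j=2^{\beta j/8}$. Note that $A_j^{p+1}2^{-2j}=2^{\sigma j}$.

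**Definition 2.** Given numbers $\xi_j\in[1,2]$, the *trapped frequencies of level* $j\ge j_0$ are
$$
\omega_j=2^j\bigl(1+(-1)^j\xi_jj^{-60}\bigr),\qquad \Omega_j=|\omega_{j+1}-2\omega_j|\sim j^{-60}2^j .
$$
Their *strengths* are $M_{\omega_j}=j^2P_j$ and $M_{\Omega_j}=j^{-148}P_j$. The *band* of a trapped frequency $\lambda$ of level $j$ is $B_\lambda=\{\omega:|\omega-\lambda|\le j^4/R_j\}$.

The next lemma is proved in Appendix A.

**Lemma 1.** *The $\xi_j$ can be chosen so that the following holds for all large $j_0$. The bands are pairwise disjoint. If $j\ge j_0$, $k\in\mathbb Z^2$, $0<|k|\le N_j$ and*
$$
k\notin\mathcal K=\{\pm(1,0),\ \pm(0,1),\ \pm(-2,1)\},
$$
*then $|k_1\omega_j+k_2\omega_{j+1}|$ is at distance at least $2^{3j/4}$ from every band.*

Set $m(\omega)=M_\lambda$ if $|\omega|\in B_\lambda$, and $m(\omega)=1$ if $|\omega|$ lies in no band. Then
$$
m(\omega)\lesssim\langle\omega\rangle^\gamma\log^C(2+|\omega|)\lesssim\langle\omega\rangle^{b-\sigma/4}\le\langle\omega\rangle^{1/2}. \tag{2}
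$$
For $\omega\in\mathbb R$ and radial $f$, let $w$ solve
$$
w''+\omega^2\rho w=rf,\qquad w(0)=w'(0)=0, \tag{3}
$$
and put $\mathcal S_\omega f=\sup_r(|w'|+|\omega w|)$.

**Theorem 1.** *Let $0<\delta\le1/8$. If $j_0$ is large, there is a radial density $\rho$, smooth for $x\neq0$, such that*
$$
\|\rho-1\|_{C^\alpha}\le\delta,\qquad \rho=1\ \text{ for }|x|\ge\delta,\qquad |\nabla\rho(x)|\lesssim\frac{|\log|x||}{|x|}, \tag{4}
$$
*and the following holds.*

- *For each trapped frequency $\lambda$ of level $j$ there is a real radial $\varphi_\lambda\in H^2$, supported in $r\le3R_j$. With $e_\lambda=(\Delta+\lambda^2\rho)\varphi_\lambda$ and $\ell_\lambda=\lambda^2(\rho\varphi_\lambda,\varphi_\lambda)$, it satisfies*
$$
|\varphi_\lambda|\lesssim\langle\lambda r\rangle^{-1},\qquad \ell_\lambda\sim R_j,\qquad |e_\lambda|_1+\lambda M_\lambda|(e_\lambda,\varphi_\lambda)|\lesssim M_\lambda^{-1}. \tag{5}
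$$
*As $\lambda\to\infty$, $\varphi_\lambda(s/\lambda)\to(\sin s)/s$ uniformly on bounded sets.*

- *For all real $\omega$,*
$$
\mathcal S_\omega f\lesssim m(\omega)|f|_1 . \tag{6}
$$

- *If $\lambda$ has level $j$ and $f$ is supported in $r\le6R_j$, then for all real $\omega$,*
$$
\mathcal S_\omega f\lesssim\bigl(1+2^{-j/6}|\omega-\lambda|\bigr)\bigl(\lambda M_\lambda|(f,\varphi_\lambda)|+|f|_1\bigr). \tag{7}
$$

**Remark 1.** For a density of bounded variation in $r$, the Gronwall argument of [3] gives (6) with $m=1$. Here the variation is infinite and (6) loses derivatives. Estimate (7) says that near a trapped frequency the loss affects only one component of $f$.

*Proof.* We define the medium in terms of the travel time $y$. Given a small continuous function $\eta(y)$, set $r=\int_0^ye^{2\eta}$ and $\rho=e^{-4\eta}$. If $\phi$ is a real solution of $\partial_r^2\phi+\omega^2\rho\phi=0$, then $Z=e^\eta\partial_r\phi+i\omega e^{-\eta}\phi$ satisfies
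$$
\partial_yZ=i\omega Z+\eta'(y)\overline Z \tag{8}
$$
wherever $\eta$ is smooth.

To $\omega_j$ we attach the interval $[y_-,y_+]=[R_j,1.2R_j]$, and to $\Omega_j$ the interval $[1.3R_j,1.5R_j]$. These intervals, the *mirrors*, are disjoint because $R_{j-1}/R_j=4^b>1.5$. On the mirror of $\lambda$ we put
$$
\eta(y)=\lambda^{-1}\Gamma_\lambda'(y)\sin(2\lambda y+\vartheta_\lambda),\qquad \Gamma_\lambda(y)=\Theta\Bigl(\frac{y-y_-}{y_+-y_-}\Bigr)\log M_\lambda ,
$$
with phases $\vartheta_\lambda$ to be chosen. Elsewhere $\eta=0$.

On a mirror of level $j$ we have $|\eta|\lessapprox2^{-\beta j}$ and $|\eta'|\lesssim j/R_j$, so the $C^\alpha$ norm of this piece is $\lessapprox2^{(\alpha-\beta)j}$. Hence (4) holds for large $j_0$, whatever the phases. Moreover $\rho(0)=1$, and the mirrors of level $j$ lie in $R_j/2\le r\le2R_j$.

**Proposition 1.** *Let $Z$ solve (8), with $\omega\ge0$, on the mirror of a frequency $\lambda$ of level $j$. Write $\Gamma=\Gamma_\lambda$. For $y,y'$ in this mirror,*
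$$
|Z(y)|\le e^{Cj^{-2}}e^{|\Gamma(y)-\Gamma(y')|}\,|Z(y')| .
$$
*If $\omega\notin B_\lambda$, the factor involving $\Gamma$ can be omitted. Finally, given $z\ne0$, one can choose $\vartheta_\lambda$ so that the solution with $\omega=\lambda$ and $Z(y_-)=z$ satisfies $|Z|\le2e^{-\Gamma}|z|$.*

*Proof.* Let $W=e^{-i\omega y}Z$ and $\vartheta=\vartheta_\lambda$. Then $W'=(\nu+Q')\overline W$, where $Q(y_-)=0$ and
$$
\nu=\Gamma'e^{i\vartheta+2i(\lambda-\omega)y},\qquad Q'=\Gamma'e^{-i\vartheta-2i(\lambda+\omega)y}+\lambda^{-1}\Gamma''\sin(2\lambda y+\vartheta)e^{-2i\omega y}.
$$
We have $\int(|\nu|+|Q'|)\lesssim j$. An integration by parts gives $|Q|\lesssim j/(\lambda R_j)\lesssim j^{-3}$. The function $V=W-Q\overline W$ satisfies $V'=\nu\overline W-Q\,\overline{(\nu+Q')}\,W$. Therefore
$$
|V'-\nu\overline V|\le\epsilon(y)|V|,\qquad \int\epsilon\lesssim j^{-2},\qquad |V|=(1+O(j^{-3}))|Z| .
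$$
Since $|\nu|=\Gamma'$, Gronwall's lemma gives the first claim. If $\omega\notin B_\lambda$, the primitive of $\nu$ is $O(j/(R_j|\omega-\lambda|))=O(j^{-3})$. We may then absorb $\nu$ into $Q'$, which gives the second claim.

Now let $\omega=\lambda$ and $Y=e^{\Gamma-i\vartheta/2}V$. Then $|Y'-2\Gamma'\operatorname{Re}Y|\le\epsilon|Y|$. The backward flow of $Y'=2\Gamma'\operatorname{Re}Y$ has norm at most one and fixes $i$. By Duhamel's formula, the solution with $Y(y_+)=i$ is $i+O(j^{-2})$ on the whole mirror. For this solution $|Z|\le2e^{-\Gamma}|Z(y_-)|$, and
$$
\arg Z(y_-)=\lambda y_-+\vartheta/2+\pi/2+O(j^{-2}).
$$
This argument is continuous in $\vartheta\in\mathbb R$, so it takes every value. Since (8) is real linear, the last claim follows. $\square$

Let $\Phi_\lambda,\Psi_\lambda$ solve $\phi''+\lambda^2\rho\phi=0$, with Cauchy data $(0,\lambda)$ and $(1,0)$ at $r=0$. We want each $\Phi_\lambda$ to decay across its own mirror. Keep first only the mirrors of level at most $n$. The value of $Z$ at the inner end of a mirror depends only on the mirrors inside it, so Proposition 1 lets us choose the phases one after another, going outwards. Then let $n\to\infty$ along a subsequence on which every phase converges modulo $2\pi$. The densities converge uniformly and each $\Phi_\lambda$ converges in $C^1_{\rm loc}$, so the decay persists. This fixes $\rho$.

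From now on we view $\Gamma_\lambda$ as a function of $r$. Between mirrors $|Z|$ is constant. The bands are disjoint and $\sum j^{-2}<\infty$, so every solution of $\phi''+\omega^2\rho\phi=0$ obeys
$$
(|\phi'|+|\omega\phi|)(r)\lesssim e^{|\Gamma_\lambda(r)-\Gamma_\lambda(r')|}\,(|\phi'|+|\omega\phi|)(r')\qquad\text{if }|\omega|\in B_\lambda . \tag{9}
$$
The same holds without the exponential if $|\omega|$ lies in no band. Duhamel's formula now gives (6). We also obtain
$$
|\Phi_\lambda'|+\lambda|\Phi_\lambda|\lesssim\lambda e^{-\Gamma_\lambda},\qquad |\Psi_\lambda'|+\lambda|\Psi_\lambda|\lesssim\lambda e^{\Gamma_\lambda}. \tag{10}
$$

Put $\zeta=\Theta(3-r/R_j)$ and $\varphi_\lambda=\zeta\Phi_\lambda/(\lambda r)$. Then $\lambda re_\lambda=2\zeta'\Phi_\lambda'+\zeta''\Phi_\lambda$ is supported where $e^{\Gamma_\lambda}=M_\lambda$. All the upper bounds in (5) follow from (10). On $[0,R_j/2]$ we have $\Phi_\lambda'^2+\lambda^2\rho\Phi_\lambda^2\gtrsim\lambda^2$ by (9), while
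$$
\int_0^{R_j/2}(\Phi_\lambda'^2-\lambda^2\rho\Phi_\lambda^2)\,dr=(\Phi_\lambda\Phi_\lambda')(R_j/2)=O(\lambda).
$$
As $\lambda R_j$ is large, $\ell_\lambda\gtrsim R_j$. Since $\rho(s/\lambda)\to1$, we have $\Phi_\lambda(s/\lambda)\to\sin s$ in $C^1$ on bounded sets, which gives the stated limit.

It remains to prove (7). For $\omega=\lambda$ the solution of (3) is
$$
w_\lambda(r)=\lambda^{-1}\Phi_\lambda(r)\int_0^r\Psi_\lambda f\,r'dr'-\lambda^{-1}\Psi_\lambda(r)\int_0^r\Phi_\lambda f\,r'dr' .
$$
Write the last integral as $\int_0^\infty-\int_r^\infty$, and note that $\int_0^\infty\Phi_\lambda f\,r\,dr=\lambda(f,\varphi_\lambda)+O(M_\lambda^{-1}|f|_1)$. Since $\Gamma_\lambda$ is nondecreasing, (10) gives (7) at $\omega=\lambda$.

For $\omega\in B_\lambda$, the difference $d=w-w_\lambda$ solves $d''+\omega^2\rho d=(\lambda^2-\omega^2)\rho w_\lambda$. By (9), on $r\le6R_j$,
$$
|d'|+|\omega d|\lesssim M_\lambda R_j|\omega-\lambda|\,\mathcal S_\lambda f\lesssim2^{-j/6}|\omega-\lambda|\,\mathcal S_\lambda f .
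$$
Beyond $6R_j$ there is no source and $\Gamma_\lambda$ is constant, so (9) propagates the bound on $w$.

For $\omega\notin B_\lambda$ we have $|\omega-\lambda|\ge2^{2j/3}$. Then $m(\omega)\lesssim\langle\omega\rangle^{1/2}\lesssim2^{-j/6}|\omega-\lambda|$, and (7) follows from (6). $\square$

## 2. Concentration of the energy

We come to the main result.

**Theorem 2.** *Let $3<p\le5$, $0<\alpha<(p-3)/(p+1)$ and $0<\delta\le1/8$. Let $\rho$ be the density of Theorem 1, which satisfies (4). There are radial data, supported in $1/8\le|x|\le9$ and of arbitrarily small $H^1\times L^2$ norm, with the following property. Equation (1) has a strong solution on an interval $[0,T)$ with $T\le1$, and for some $E_*>0$,*
$$
\lim_{t\uparrow T}\int_{|x|\le3(T-t)}e(t,x)\,dx=E_* . \tag{11}
$$
*In particular $(u,\partial_tu)$ has no limit in $H^1\times L^2$ at time $T$, and there is no global strong solution with these data.*

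**Remark 2.** The condition $p>3$ is necessary, as explained in the introduction. We do not claim that the bound on $\alpha$ is optimal. The data are supported where the medium is homogeneous, but the construction does not make them smooth. We do not know whether $C^\infty$ data can blow up.

*Proof.* It is convenient to place the singularity at $t=0$. The cascade starts at a large level $J>j_0+1$, and we put $\varepsilon=J^{-3}$. All constants below are independent of $J$. We write $\varphi_j,\ell_j$ for $\varphi_{\omega_j},\ell_{\omega_j}$, and $\tilde\varphi_j$ for $\varphi_{\Omega_j}$.

**The cascade.** Set
$$
t_j=-\sum_{i\ge j}\tau_i,\qquad \Theta_j(t)=\Theta\Bigl(\frac{t-t_j}{\tau_j}\Bigr),\qquad I_j=\Bigl[t_j-\frac{\tau_{j-1}}4,\ t_{j+1}+\frac{\tau_{j+1}}4\Bigr].
$$
We prescribe the amplitudes
$$
a_j=\varepsilon\,\ell_j^{-1/2}\sin\bigl(\tfrac\pi2\Theta_{j-1}\bigr)\cos\bigl(\tfrac\pi2\Theta_j\bigr)\quad(j\ge J),\qquad a_j=0\quad(j<J).
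$$
On $I_j$ only $a_j$ and $a_{j+1}$ can be nonzero, and
$$
\ell_ja_j^2+\ell_{j+1}a_{j+1}^2=\varepsilon^2\quad\text{on }I_j,\qquad j\ge J. \tag{12}
$$
Let $\mathbb M$ denote the mean over independent angles $\theta_i$, and let $U_0=\sum_ia_i\varphi_i\cos\theta_i$. Define phases $\psi_j(t)$, up to arbitrary constants, and coupling coefficients $g_j(t)$ by
$$
\dot\psi_j=\frac{\omega_j}{\ell_j}\,\mathbb M\bigl[(F'(U_0)\varphi_j,\varphi_j)\sin^2\theta_j\bigr],\qquad g_j=\mathbb M\bigl[(F(U_0),\tilde\varphi_j)\cos(\theta_{j+1}-2\theta_j)\bigr]. \tag{13}
$$
The following lemma is proved in Appendix B.

**Lemma 2.** *If $J$ is large and $j\ge J$, then $g_j\gtrsim a_j^2a_{j+1}(\varepsilon A_j)^{p-3}2^{-3j}$ on $I_j$.*

The amplitude of the auxiliary wave is
$$
c_j=\kappa_j\,\frac{\ell_{j+1}a_{j+1}\dot a_{j+1}}{\omega_{j+1}\,g_j},\qquad \kappa_j=\Theta\bigl(j^8\sin(\pi\Theta_j)\bigr)\qquad(j\ge J). \tag{14}
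$$
We take $c_j=0$ where $\kappa_j=0$, and $c_{J-1}=0$. For $t<0$ the approximate solution is
$$
v=\sum_{j\ge J}\Bigl[a_j\varphi_j\cos(\omega_jt+\psi_j)+c_j\tilde\varphi_j\sin\bigl((\omega_{j+1}-2\omega_j)t+\psi_{j+1}-2\psi_j\bigr)\Bigr].
$$
We extend $v$ evenly to $t>0$. Away from $x=0$ the sum is locally finite. For large $J$, $v$ is supported in $|t|\le1/4$, $r\le3R_J$.

We record some bounds on $I_j$, writing $A=A_j$ and $\tau=\tau_j$. Since $p>3$, we have $\int\langle2^jr\rangle^{-p}r^2dr\lesssim2^{-3j}$. Hence, for $n\le3$,
$$
|\partial_t^n\psi_j|+|\partial_t^n\psi_{j+1}|\lesssim2^{n\sigma j}\quad(n\ge1),\qquad \tau^n|\partial_t^ng_j|\lesssim(\varepsilon A)^p2^{-3j}.
$$
On the support of $\kappa_j$, Lemma 2 gives $g_j\gtrsim j^{-16}(\varepsilon A)^p2^{-3j}$. Also
$$
\frac{\varepsilon^22^{-j}\tau^{-1}}{(\varepsilon A)^p2^{-3j}}=\varepsilon^{2-p}j^{-200}A\le j^{-191}A .
$$
One derivative in (14) costs at most a total factor $j^{32}$, so
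$$
|c_j|+\tau|\dot c_j|\lesssim j^{-150}A . \tag{15}
$$
Thus on $I_j$ the function $v$ is a sum of three waves $\operatorname{Re}(h(t)e^{i\mu t})\varphi_\lambda$. Here $\mu$ is $\omega_j$, $\omega_{j+1}$ or $\omega_{j+1}-2\omega_j$, $\lambda=|\mu|$, and
$$
|h\varphi_\lambda|\lesssim A\langle2^jr\rangle^{-1},\qquad \tau^{1/2}|h|\lesssim j^{-2}M_\lambda,\qquad |\partial_t^nh|\lessapprox A\,2^{n\sigma j}\quad(n\le3). \tag{16}
$$

**The error.** We work on $0\le r\le10$. For $w(t,r)$ with $\hat w(\omega,\cdot)\in C^1$ and $\hat w(\omega,0)=0$, set
$$
w^*(\omega)=\sup_{r\le10}\bigl(|\partial_r\hat w|+|\omega\hat w|\bigr),\qquad \|w\|_{\mathcal X}=\|w^*\|_{L^2}+\|\langle\omega\rangle^{-b}w^*\|_{L^1}.
$$
This defines a Banach space $\mathcal X$. Let $w=\mathcal Gf$ be the solution of $\partial_r^2w-\rho\partial_t^2w=rf$ obtained by solving (3) at each frequency, so that $w^*(\omega)\le\mathcal S_\omega\hat f(\omega)$. With $\mathcal R=\rho\partial_t^2v-\Delta v+F(v)$, the function $u=v+w/r$ solves (1) for $0<r<10$ provided that
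$$
w=\mathcal G\mathcal R+\mathcal G\bigl[F(v+w/r)-F(v)\bigr]. \tag{17}
$$

**Proposition 2.** *We have $\|\mathcal G\mathcal R\|_{\mathcal X}\lesssim J^{-1}$.*

*Proof.* By symmetry it is enough to treat $t<0$. Take smooth functions $\chi_j$, $j\ge J-1$, supported in $I_j$, with $|\partial_t^n\chi_j|\lesssim\tau_j^{-n}$ and $\sum\chi_j=1$ on $[t_{J-1},0)$. We show that $\|\mathcal G(\chi_j\mathcal R)\|_{\mathcal X}$ is $O(j^{-2})$ for $j\ge J$, and $O(J^{-1})$ for $j=J-1$.

Call a quantity *negligible* if it decays exponentially in $j$. Put $\|f\|=\int\|f(\cdot,r)\|_{L^2}\,r\,dr$. By Minkowski's inequality, $\|f\|$ controls the $L^2_\omega$ norm of $|\hat f(\omega)|_1$.

Let $\theta=(\theta_j,\theta_{j+1})$ and $U=U_0+c_j\tilde\varphi_j\sin(\theta_{j+1}-2\theta_j)$. Expand $F(U)=\sum_{k\in\mathbb Z^2}F_k(t,r)e^{ik\cdot\theta}$. Shifting both angles by $\pi$ changes the sign of $U$, so $F_0=0$. Then
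$$
\chi_jF(v)=\sum_{k\neq0}e^{i\varpi_kt}f_k,\qquad \varpi_k=k_1\omega_j+k_2\omega_{j+1},\qquad f_k=\chi_je^{i(k_1\psi_j+k_2\psi_{j+1})}F_k .
$$
We apply Parseval's identity to three angular derivatives of $F(U)$ and to two angular derivatives of $\partial_tF(U)$. This gives
$$
\sum_k|k|^4\bigl(|f_k|+2^{-\sigma j}|\partial_tf_k|\bigr)^2\lessapprox A^{2p}\langle2^jr\rangle^{-2p}.
$$
Since $A^p2^{-2j}\tau^{1/2}=j^{100}2^{-\gamma j}$, the Cauchy–Schwarz inequality yields
$$
\sum_{|k|\ge n}|k|^{1/2}\bigl(\|f_k\|+2^{-\sigma j}\|\partial_tf_k\|\bigr)\lessapprox n^{-1/2}2^{-\gamma j}. \tag{18}
$$
Each of the three waves contributes to the linear part of $\chi_j\mathcal R$ the term
$$
\chi_je^{i\mu t}\bigl[(i\mu\dot h+\tfrac12\ddot h)\rho\varphi_\lambda-\tfrac12he_\lambda\bigr]
$$
and its conjugate. We treat the resulting terms in four groups.

*Terms containing $e_\lambda$.* By (5), (7) and $\mathcal S_{-\omega}=\mathcal S_\omega$, such a term gives
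$$
w^*(\omega)\lesssim M_\lambda^{-1}\bigl(1+2^{-j/6}|\omega-\mu|\bigr)\,|\widehat{\chi_jh}(\omega-\mu)| .
$$
By (16) and $\sigma<1/6$, the $L^2$ norm is $O(j^{-2})$. Since $\langle\omega\rangle^{-b}\le\lambda^{-b}\langle\omega-\mu\rangle^b$ and $b<1/2$, the weighted $L^1$ norm is
$$
\lesssim\lambda^{-b}M_\lambda^{-1}\|\chi_jh\|_{H^2}\lessapprox2^{(2\sigma-b)j},
$$
which is negligible.

All other terms have the form $e^{i\varpi t}f$. By (16) and (18), the sum of $\|f\|+2^{-\sigma j}\|\partial_tf\|$ over these terms is $\lessapprox2^{-\gamma j}$. Since $\langle\omega\rangle^{-b}m(\omega)\lesssim1$, their total contribution to the weighted $L^1$ norm is $\lessapprox2^{(\sigma-\gamma)j}$. It remains to estimate $\|w^*\|_{L^2}$.

*Harmonics with $|k|>N_j$.* By (2),
$$
m(\omega)\lessapprox2^{\gamma j}|k|^{1/2}\bigl(1+2^{-j}|\omega-\varpi_k|\bigr).
$$
By (6) and (18), these terms contribute $\lessapprox N_j^{-1/2}$, which is negligible.

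*Harmonics with $|k|\le N_j$ and $k\notin\mathcal K$.* Lemma 1 and (2) give $m(\omega)\lesssim1+|\omega-\varpi_k|$. These terms contribute $\lessapprox2^{(\sigma-\gamma)j}$.

*Resonant terms.* Up to conjugation, we are left with three terms $e^{i\mu t}f$, where $\varpi_k=\mu$ and
$$
f=f_k+\chi_j(i\mu\dot h+\tfrac12\ddot h)\rho\varphi_\lambda .
$$
Since $\lambda|(f,\varphi_\lambda)|\lesssim|f|_1$, estimate (7) gives
$$
\|w^*\|_{L^2}\lesssim\lambda M_\lambda\|(f,\varphi_\lambda)\|_{L^2_t}+\|f\|+2^{-j/6}M_\lambda\|\partial_tf\| .
$$
The last two terms are negligible. So is the contribution of $\ddot h$ to the first, which is $\lessapprox2^{(\sigma-1)j}$, and we omit it from now on. Let
$$
D=\frac{2^{-j}}{A\tau}=j^{-200}A^p2^{-3j}.
$$
A pointwise bound $|(f,\varphi_\lambda)|\le qD$ implies
$$
\lambda M_\lambda\|(f,\varphi_\lambda)\|_{L^2_t}\lesssim q\,\frac{\lambda M_\lambda}{2^jP_j}\lesssim\begin{cases}qj^2,&\lambda=\omega_j,\ \omega_{j+1},\\ qj^{-208},&\lambda=\Omega_j.\end{cases} \tag{19}
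$$

For $\lambda=\Omega_j$ no cancellation is needed. We have $|(F_k,\tilde\varphi_j)|\lesssim A^p2^{-3j}=j^{200}D$. By (15), $|\dot h|\lesssim j^{50}A/\tau$, so the linear term gives $|\dot h|\ell_\lambda/\lambda\lesssim j^{110}D$. The contribution is therefore $O(j^{-8})$.

For the two main waves we expand $F(U)$ to first order in $c_j$. Paired with $\varphi_j$ or $\varphi_{j+1}$, the remainder is at most a constant times
$$
A^{p-2}c_j^2\int\langle2^jr\rangle^{1-p}\tilde\varphi_j^2\,r^2dr\lesssim A^{p-2}c_j^2\,2^{-2j}\Omega_j^{-1}\lesssim j^{-40}D .
$$
The function $U_0$ is even in each angle, and $\partial_{\theta_l}F(U_0)=-a_l\varphi_lF'(U_0)\sin\theta_l$. Integrating by parts in the angles and using (13), we find for $l=j,j+1$
$$
\mathbb M\bigl[(F(U_0),\varphi_l)e^{-i\theta_l}\bigr]=\frac{\ell_l}{\omega_l}a_l\dot\psi_l .
$$
In the same way, on the support of $c_j$,
$$
\mathbb M\bigl[(F'(U_0)\tilde\varphi_j,\varphi_l)\sin(\theta_{j+1}-2\theta_j)e^{-i\theta_l}\bigr]=\begin{cases}2ig_j/a_j,&l=j,\\-ig_j/a_{j+1},&l=j+1.\end{cases}
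$$
The linear term has $h=a_le^{i\psi_l}$. Apart from the common factor $\chi_je^{i\psi_l}$, it contributes $(\ell_l/\omega_l)(i\dot a_l-a_l\dot\psi_l)$. The terms in $\dot\psi_l$ cancel. For $j\ge J$, by (12) and (14), the two projections reduce to
$$
i\ell_j\dot a_j\Bigl(\frac1{\omega_j}-\frac{2\kappa_j}{\omega_{j+1}}\Bigr)+O(j^{-40}D),\qquad i(1-\kappa_j)\frac{\ell_{j+1}\dot a_{j+1}}{\omega_{j+1}}+O(j^{-40}D).
$$
Here $\ell_l|\dot a_l|/\omega_l\lesssim\varepsilon D\,\tau\dot\Theta_j$ and $\omega_{j+1}=2\omega_j(1+O(j^{-60}))$. The functions $\Theta$ and $1-\Theta$ are nonnegative with bounded second derivative, so $\Theta'^2\lesssim\min(\Theta,1-\Theta)$. Hence $\tau\dot\Theta_j\lesssim j^{-4}$ wherever $\kappa_j\ne1$. Both projections are thus $O(j^{-4}D)$, and (19) gives $O(j^{-2})$.

For $j=J-1$ only the wave of frequency $\omega_J$ is present. Its projection is $i\ell_J\dot a_J/\omega_J=O(\varepsilon D)$, and (19) gives $O(\varepsilon J^2)=O(J^{-1})$. $\square$

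**Proposition 3.** *For large $J$, equation (17) has a real solution $w$ which is even in $t$, is supported in $|t|\le\frac14+2r$, and satisfies $\|w\|_{\mathcal X}\les​sim J^{-1}$.*

*Proof.* By (2), (6) and the Cauchy–Schwarz inequality,
$$
\|\mathcal Gf\|_{\mathcal X}\lesssim\int_0^{10}\|rf(\cdot,r)\|_{H^{1/2}(\mathbb R)}\,dr . \tag{20}
$$
Write $\delta_sw=w(\cdot+s,r)-w(\cdot,r)$. From $|\hat w|\lesssim\min(r,\langle\omega\rangle^{-1})w^*$ we get
$$
|w|\lesssim r^{1-b}\|w\|_{\mathcal X},\qquad |\delta_sw|\lesssim|s|^{1-b}\|w\|_{\mathcal X}. \tag{21}
$$
The $j$-th term of $rv$ is $O(A_j\min(r,2^{-j}))$, and its time derivative is $O(A_j)$. Summing over $j$ gives $|rv|\lesssim r^{1-b}$ and $|\delta_s(rv)|\lesssim|s|^{1-b}$.

Let $\|w_1\|_{\mathcal X},\|w_2\|_{\mathcal X}\le\epsilon\le1$, and put $d=w_1-w_2$. Then
$$
r\bigl[F(v+w_1/r)-F(v+w_2/r)\bigr]=Vd,\qquad V=\int_0^1F'\bigl(v+(w_2+zd)/r\bigr)\,dz .
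$$
With $K(r)=(\epsilon+\mathbf 1_{r\le3R_J})^{p-1}r^{-b(p-1)}$, the preceding bounds give
$$
|V|\lesssim K,\qquad |\delta_sV|\lesssim K\min(1,|s|/r)^{1-b}.
$$
Also $\|d\|_{L^2_t}\lesssim r\|d\|_{\mathcal X}$ and $\|\delta_sd\|_{L^2_t}\lesssim\min(r,|s|)\|d\|_{\mathcal X}$. We use the formula $\|g\|_{\dot H^{1/2}}^2\sim\int\|\delta_sg\|_2^2\,s^{-2}ds$ and the fact that $1-b>1/2$ to obtain
$$
\|Vd\|_{H^{1/2}_t}\lesssim r^{1/2}K(r)\|d\|_{\mathcal X}.
$$
Since $b(p-1)<3/2$, the integral $\int_0^{10}r^{1/2}K\,dr$ tends to $0$ as $\epsilon\to0$ and $J\to\infty$. By (20) and Proposition 2, the right side of (17) is a contraction on a ball of radius $C/J$.

The iteration preserves realness and evenness. The Duhamel kernel of (3) is entire in $\omega$, and polynomially bounded for real $\omega$. Its Volterra series bounds it by $(r-r')e^{2|\omega|(r-r')}$. By the Paley–Wiener theorem, it is the Fourier transform of a distribution supported in $|t|\le2(r-r')$. So the iteration also preserves the support condition. $\square$

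**The solution.** Put $z=w/r$ and $u=v+z$ on $\mathbb R\times\{|x|<10\}$. We first compute the energy of $v$ on $I_j$, as $j\to\infty$. By (5), for any two of the frequencies $\lambda,\lambda'$ which are present,
$$
(\partial_r\varphi_\lambda,\partial_r\varphi_{\lambda'})=\lambda^2(\rho\varphi_\lambda,\varphi_{\lambda'})+o(R_j).
$$
Exchanging $\omega_j$ and $\omega_{j+1}$ in this identity shows that both sides are $o(R_j)$ for this pair. By (15) and (16), the auxiliary wave and the terms $\dot h\varphi_\lambda$ have energy $o(1)$. The potential energy is $O(2^{(\sigma-1)j})$. Hence, by (12),
$$
E[v](t)\longrightarrow E_*:=2\pi\varepsilon^2\qquad(t\to0). \tag{22}
$$

By Hardy's inequality, $z$ and its first derivatives are in $L^2_{t,x}$. By (21), $|z|\lesssim r^{-b}$. Moreover
$$
\sup_{r/2\le r'\le r}|z(t,r')|\le\frac2r\int_0^r|\partial_rw|\,dr',
$$
and the right side is bounded in $L^2_t$ uniformly in $r$. For $q\ge2$ it follows that
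$$
\bigl\||z|^q\bigr\|_{L^1_tL^n_x}\lesssim\sum_{r=10\cdot2^{-i},\ i\ge0}r^{3/n-b(q-2)} .
$$
Since $p\le5$ and $b<1/2$, this is finite for $(q,n)=(p,2)$ and for $(q,n)=(p-1,3)$.

Thus $u\in H^1_{\rm loc}$ and $F(u)\in L^1_{\rm loc}$ in space-time. A point of $\mathbb R^3$ has zero $H^1$ capacity, so (1) holds across $x=0$ as well, for all times. On bounded time intervals at positive distance from $t=0$, the function $v$ is bounded. There we have $F(u)\in L^1L^2$ and $u\in L^{p-1}L^{3(p-1)}$. The linear energy theory then makes $(u,\partial_tu)$ continuous in $H^1_{\rm loc}\times L^2_{\rm loc}$ for $t\ne0$. Away from $x=0$ the same holds for all $t$.

Since $\iint(|\partial_tw|^2+|\partial_rw|^2)\,dr\,dt\lesssim J^{-2}$, there is $T\in[1/2,1]$ such that $(u,\partial_tu)(-T)$ has norm $O(J^{-1})$ in $H^1\times L^2(|x|<10)$. By Proposition 3 this pair vanishes for $|x|<1/8$. We multiply it by a radial cutoff equal to $1$ on $|x|\le8$ and supported in $|x|\le9$. These are our data.

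Let $u^\flat$ be the global solution with these data at time $-T$ for the equation with $\rho=1$ [9, 18]. Both $u$ and $u^\flat$ are radial with locally bounded energy, hence bounded on $1\le|x|\le8$ for $|t|\le T$, and they solve the same equation there. By finite speed of propagation they agree for $3<|x|<6$, $|t|\le T$. We redefine $u$ as $u^\flat$ for $|x|\ge4$. This gives a solution on $[-T,T]\times\mathbb R^3$ which is strong on $[-T,0)$ and on $(0,T]$.

**Concentration.** Splitting frequencies at $|\omega|=n$, we have
$$
\sup_r\|(\partial_tw,\partial_rw)(\cdot,r)\|_{L^2(-s,0)}\lesssim(sn)^{1/2}\|w^*\|_{L^2}+\|w^*\|_{L^2(|\omega|>n)} .
$$
So the left side tends to $0$ with $s$. By averaging in time, there is $t'\in(-s,0)$ such that
$$
\int_0^{5s}(|\partial_tw|^2+|\partial_rw|^2)(t',r)\,dr=o(1)\qquad(s\to0).
$$
By the Hardy and Sobolev inequalities, $z(t')$ has energy $o(1)$ in $|x|\le5s$.

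If $t'\in[t_j,t_{j+1}]$, then $v(t')$ is supported in $r\le3R_j$, and $3R_j\le\tau_{j+1}\le s$ for small $s$. Let $\mathcal E(t,R)$ be the energy of $u(t)$ in $|x|\le R$. By (22), both $\mathcal E(t',s)$ and $\mathcal E(t',5s)$ equal $E_*+o(1)$. The speed of propagation is at most $2$, so the local energy inequality gives
$$
\mathcal E(t',s)\le\mathcal E(-s,3s)\le\mathcal E(t',5s).
$$
After a translation in time, this is (11). Theorem 2 is proved. $\square$

## 3. Application to weak solutions

The Galerkin method [15, Chapter 1] gives a global weak solution for all data in $H^1\times L^2$, and it requires no regularity of $\rho$. For $p\le3$ weak solutions are unique. The solution above was built to be even in time, and this shows that uniqueness fails beyond that range.

**Theorem 3.** *With the density and the data of Theorem 2, equation (1) has two distinct weak solutions on $[0,2T]$. They agree on $[0,T]$. The first has energy $E(0)$ at every time $t\neq T$. The second has energy at most $E(0)-E_*$ for all $t\ge T$.*

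*Proof.* Let $u$ be the solution of Section 2, translated to $[0,2T]$. Its energy is constant on $[0,T)$ and on $(T,2T]$. The energy in $|x|\le4$ is symmetric about $t=T$. The energy in $|x|\ge4$ is that of $u^\flat$, so it is continuous. The two constants are therefore equal. Since $u$ has bounded energy and solves (1) across $t=T$, the pair $(u,\partial_tu)$ is weakly continuous. This is the first solution.

By (11) and weak lower semicontinuity, the energy of $u(T)$ in $|x|>R$ is at most $E(0)-E_*$ for every $R>0$. Hence $E(T)\le E(0)-E_*$. Continuing $u|_{[0,T]}$ by a Galerkin solution with data $(u,\partial_tu)(T)$ gives the second solution. $\square$

## Appendix A. Choice of the frequencies

We prove Lemma 1. Take the $\xi_j$, $j\ge2$, independent and uniform in $[1,2]$. The $\omega_l$ are then independent, and $\omega_l$ is uniform on an interval of length $2^ll^{-60}$. The sign of $\omega_{i+1}-2\omega_i$ is deterministic, so each trapped frequency is a fixed integer linear form in the $\omega_l$.

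Fix $j$. Consider the forms
$$
k_1\omega_j+k_2\omega_{j+1}-\lambda,\qquad 0<|k|\le N_j,
$$
where $\lambda$ has level at most $2j$. Such a form vanishes identically only if $k\in\mathcal K$. A form which does not vanish identically involves some $\omega_l$ with $l\ge j-1$. Indeed, if the first two terms are cancelled, then $\lambda$ has level at least $j-1$ and contains no smaller index.

Put $d_j=2^{(1-\beta/2)j}$. The probability that at least one of the nontrivial forms has modulus at most $d_j$ is
$$
\lessapprox N_j^2d_j2^{-j}=2^{-\beta j/4}.
$$
By the Borel–Cantelli lemma, we can fix the $\xi_j$ so that all these forms exceed $d_j$ in modulus for all large $j$.

A band of level $i\le(1+\beta/4)j$ has half-width $i^42^{(1-\beta)i}\le d_j/4$ for large $j$. Taking $k\in\mathcal K$ and $i\le j$ shows that the bands are disjoint. For $k\notin\mathcal K$, using both $k$ and $-k$, we see that $|k_1\omega_j+k_2\omega_{j+1}|$ is at distance at least $d_j/2\ge2^{3j/4}$ from these bands.

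A band of level $i>(1+\beta/4)j$ lies above $i^{-60}2^i$. This is much larger than $N_j2^j$, so the same lower bound holds for it. $\square$

## Appendix B. The coupling coefficient

We prove Lemma 2. We use Jacobi's formula
$$
\int_0^\pi f(\cos\theta)\cos n\theta\,d\theta=\frac1{(2n-1)!!}\int_0^\pi f^{(n)}(\cos\theta)\sin^{2n}\theta\,d\theta
$$
with $n=2$ in one angle and $n=1$ in the other. It gives
$$
\mathbb M\bigl[F(X\cos\theta_1+Y\cos\theta_2)\cos(\theta_2-2\theta_1)\bigr]=X^2Y\,H(X,Y),
$$
where
$$
H(X,Y)=\tfrac13p(p-1)(p-2)\,\mathbb M\bigl[\,|X\cos\theta_1+Y\cos\theta_2|^{p-3}\sin^4\theta_1\sin^2\theta_2\bigr].
$$
The function $H$ is continuous, even in each variable, homogeneous of degree $p-3$, and positive away from the origin.

On $I_j$ write $(a_j,a_{j+1})=L(X,Y)$ with $X^2+Y^2=1$. By (12), $L\sim\varepsilon A_j$. We have
$$
g_j=a_j^2a_{j+1}L^{p-3}2^{-3j}\,G_j(X,Y),
$$
where
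$$
G_j(X,Y)=\int_0^\infty\bigl[\varphi_j^2\varphi_{j+1}\tilde\varphi_j\,H(X\varphi_j,Y\varphi_{j+1})\bigr](2^{-j}s)\,s^2ds .
$$
By Theorem 1 the integrand is $O(\langle s\rangle^{2-p})$, which is integrable. At the point $2^{-j}s$, the functions $\varphi_j,\varphi_{j+1},\tilde\varphi_j$ converge to $(\sin s)/s$, $(\sin2s)/(2s)$ and $1$, uniformly for bounded $s$. Hence, uniformly on the unit circle,
$$
G_j(X,Y)\longrightarrow\frac12\int_0^\infty s^{2-p}\phi(s)\,ds,\qquad \phi(s)=\sin^2s\,\sin2s\ H\bigl(X\sin s,\tfrac12Y\sin2s\bigr).
$$
The function $\phi$ has period $\pi$, is positive on $(0,\pi/2)$, and satisfies $\phi(\pi-s)=-\phi(s)$. Since $s^{2-p}$ is strictly decreasing, the integral over each interval $[n\pi,(n+1)\pi]$ is positive. The limit is therefore a positive continuous function on the circle, and $G_j\gtrsim1$ for large $j$. $\square$

## References

1. J. A. Armstrong, N. Bloembergen, J. Ducuing, P. S. Pershan, *Interactions between light waves in a nonlinear dielectric*, Phys. Rev. 127 (1962).
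2. N. Burq, G. Lebeau, F. Planchon, *Global existence for energy critical waves in 3-D domains*, J. Amer. Math. Soc. 21 (2008).
3. N. Burq, F. Planchon, *Smoothing and dispersive estimates for 1D Schrödinger equations with BV coefficients and applications*, J. Funct. Anal. 236 (2006).
4. C. Castro, E. Zuazua, *Concentration and lack of observability of waves in highly heterogeneous media*, Arch. Ration. Mech. Anal. 164 (2002).
5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
6. B. Dodson, S. Looi, *Quantitative scattering for the energy-critical wave equation on asymptotically flat spacetimes*, arXiv:2509.12424.
7. D. Frey, Y. Mesfun, *Global Strichartz estimates for wave equations with time-dependent structured Lipschitz coefficients*, arXiv:2606.25805.
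8. D. Frey, R. Schippa, *Strichartz estimates for equations with structured Lipschitz coefficients*, arXiv:2202.09260.
9. J. Ginibre, G. Velo, *The global Cauchy problem for the non linear Klein–Gordon equation*, Math. Z. 189 (1985).
10. M. Grillakis, *Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity*, Ann. of Math. 132 (1990).
11. S. Ibrahim, M. Majdoub, *Solutions globales de l'équation des ondes semi-linéaire critique à coefficients variables*, Bull. Soc. Math. France 131 (2003).
12. K. Jörgens, *Das Anfangswertproblem im Großen für eine Klasse nichtlinearer Wellengleichungen*, Math. Z. 77 (1961).
13. L. Kapitanski, *Global and unique weak solutions of nonlinear wave equations*, Math. Res. Lett. 1 (1994).
14. D. Lafontaine, C. Laurent, *On scattering and profile decomposition for critical nonlinear waves outside weakly trapping obstacles*, arXiv:2604.15947.
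15. J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
16. S.-Z. Looi, M. Tohaneanu, *Scattering for critical wave equations with variable coefficients*, arXiv:1912.06795.
17. F. Shao, D. Wei, Z. Zhang, *On blow-up for the supercritical defocusing nonlinear wave equation*, Forum Math. Pi 13 (2025).
18. J. Shatah, M. Struwe, *Well-posedness in the energy space for semilinear wave equations with critical growth*, Int. Math. Res. Not. (1994).
19. B. Simon, *Some Schrödinger operators with dense point spectrum*, Proc. Amer. Math. Soc. 125 (1997).
20. H. Smith, C. Sogge, *On Strichartz and eigenfunction estimates for low regularity metrics*, Math. Res. Lett. 1 (1994).
21. H. Smith, D. Tataru, *Sharp counterexamples for Strichartz estimates for low regularity metrics*, Math. Res. Lett. 9 (2002).
22. M. Struwe, *Globally regular solutions to the $u^5$ Klein–Gordon equation*, Ann. Scuola Norm. Sup. Pisa 15 (1988).
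23. T. Tao, *Finite time blowup for an averaged three-dimensional Navier–Stokes equation*, J. Amer. Math. Soc. 29 (2016).
24. T. Tao, *Finite-time blowup for a supercritical defocusing nonlinear wave system*, Anal. PDE 9 (2016).
25. D. Tataru, *Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III*, J. Amer. Math. Soc. 15 (2002).
26. E. Zuazua, *Exact controllability for semilinear wave equations in one space dimension*, Ann. Inst. H. Poincaré Anal. Non Linéaire 10 (1993).
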